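# The speed process and stationary measures for arbitrary jump rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the multi-type asymmetric simple exclusion process on $\mathbb Z$ in which each bond has its own rate. For constant rates, Amir, Angel and Valkó showed that the translation ergodic stationary measures are the monotone images of the law of the speed process. We remove translation invariance from both the measures and the dynamics. For every bounded sequence of positive rates there is one measure whose monotone images, together with the blocking measures, are all the extremal stationary measures.

In the totally asymmetric case this measure is realized by generalized speeds of the particles. For stationary ergodic rates and any asymmetry, we prove that the particles have limiting speeds, and that their joint law is such a measure.

## 1. Introduction

Fix $p\in(1/2,1]$, and put $\bar p=1-p$ and $q=\bar p/p$. The bond $x$ joins the sites $x$ and $x+1$ and has a rate $c_x\in(0,1]$. In the multi-type exclusion process each site carries a real label $Y_x$. The labels $Y_x,Y_{x+1}$ are put in decreasing order at rate $pc_x$ and in increasing order at rate $\bar pc_x$. The case $p=1$ is the TASEP.

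A *projection* of a random configuration $Y$ is the law of $(F(Y_x))_x$, where $F$ is nondecreasing and a.s. finite. Projections of stationary measures are stationary. The *cut* of $Y$ at $a$ is $\eta(x)=\mathbf 1\{Y_x\le a\}$. It evolves as an ordinary exclusion process, with $1$ for a particle and $0$ for a hole.

Start from $Y_n(0)=n$, and let $X_n(t)$ be the position of label $n$ at time $t$. Our starting point is the following theorem. The convergence is due to Mountford and Guiol [19] for $p=1$ and to Aggarwal, Corwin and Ghosal [1] for $p<1$.

**Theorem 1.1** (Amir, Angel and Valkó [4]). *Let $c\equiv1$. The law of the speeds $U_n=\lim X_n(t)/t$ is stationary. Every stationary measure that is invariant and ergodic under translations is one of its projections.*

For other rates the stationary measures are not explicit, even with one type of particle. One family survives unchanged. Let $\pi$ be the two-sided Mallows permutation of $\mathbb Z$ with parameter $q$ [14], which is the identity if $q=0$. The law $\beta$ of $(-\pi(x))_x$ is reversible for every $c$. Its cuts are the *blocking measures* $\beta_k$, carried by the finite rearrangements of $\mathbf 1\{x\ge-k\}$.

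### 1.1. Main results

The first three theorems make no assumption on the rates.

**Theorem 1.2.** *For every $c$ there is a stationary measure $\mu^c$ on $\mathbb R^{\mathbb Z}$ such that the extremal stationary measures of the multi-type process are exactly the projections of $\mu^c$ and the projections of $\beta$.*

The main work concerns measures on $\{0,1\}^{\mathbb Z}$. The current of a stationary $\nu$,
$$J(\nu)=c_x\big[p\,\nu(\eta(x)=1,\eta(x+1)=0)-\bar p\,\nu(\eta(x)=0,\eta(x+1)=1)\big],$$
does not depend on $x$. Let $J^*$ be its maximum. Let $\mathcal E$ consist of the extremal stationary measures with positive current, together with the point masses $\delta_0,\delta_1$ on the constant configurations.

**Theorem 1.3.** *The set $\mathcal E$ is totally ordered by stochastic domination. If $\nu\le\nu'$ are in $\mathcal E$, then $\eta\le\eta'$ a.s. under every stationary basic coupling of them. Each value below $J^*$ is the current of at most two members of $\mathcal E$.*

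For general rates one cannot expect $X_n(t)/t$ to converge. In the TASEP the measure $\mu^c$ still governs which particles get ahead.

**Theorem 1.4.** *Let $p=1$. For every $c$ there is a function $(U_n)$ of the Poisson clocks, with law $\mu^c$, such that a.s. $U_i<U_j$ implies $X_i(t)<X_j(t)$ for all large $t$.*

### 1.2. Results: Random rates

When the rates are ergodic, true speeds exist.

**Theorem 1.5.** *Let $(c_x)$ be stationary and ergodic, and let $p\in(1/2,1]$.*

*(i) Under the joint law of the rates and the process, $X_n(t)/t$ converges in probability to a limit $U_n$. The convergence is almost sure on $\{U_n\ne0\}$. The law of $U_0$ has no atom except possibly at $0$.*

*(ii) For a.e. $c$, the conditional law of $(U_n)$ given $c$ can be taken as $\mu^c$ in Theorem 1.2. The members of $\mathcal E$ are the conditional laws of $(\mathbf 1\{U_n\le u\})_n$, $u\in\mathbb R$, and of $(\mathbf 1\{U_n<0\})_n$. The cut at $u$ has current $-\mathbb E[U_0;\,U_0\le u]$.*

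**Remarks.** With one type of particle and constant rates, the stationary measures were classified by Liggett [17]. For inhomogeneous rates, Chayes and Liggett [13] classified those with zero current and gave conditions for others to exist. The first part of our proof of Theorem 1.3 follows these papers in counting sign changes. Their remaining case, a single sign change, is excluded here by Proposition 4.2. Stationary measures were constructed in [8] for the TASEP with a slow bond, and in [6] for ergodic rates and a closed set of densities. An atom of $U_0$ at $0$ corresponds to a plateau of the flux, which does occur [5].

Three questions are left open. We do not have Theorem 1.4 for $p<1$. For rates that are not ergodic, we do not know whether every current below $J^*$ occurs in $\mathcal E$, or how many members have current $J^*$. We also do not know whether the convergence in Theorem 1.5 is almost sure on $\{U_n=0\}$.

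### 1.3. Overview of the paper

Sections 2 and 3 contain coupling estimates and a duality. Theorem 1.3 is proved in Section 4, and Theorems 1.2 and 1.4 in Section 5. Section 6 studies the flux for random rates, and Section 7 proves Theorem 1.5.

## 2. Preliminaries

### 2.1. Construction of the process

Bond $x$ carries Poisson processes of *right arrows*, at rate $pc_x$, and *left arrows*, at rate $\bar pc_x$. They sort the two labels in decreasing and increasing order respectively. Coupled processes always use the same arrows.

Any countable family of stationary measures on $\{0,1\}^{\mathbb Z}$ has a stationary coupling, obtained as a Cesàro limit. A stationary measure is extremal exactly when the process is ergodic in time. Hence projections preserve extremality, and the ergodic components of a stationary coupling of extremal measures have the same marginals.

A *height function* of $\eta$ satisfies $h(x-1)-h(x)=\eta(x)$, and $h_t(x)-h_0(x)$ is the net number of jumps across bond $x$. The coupling preserves the order of configurations and the order of heights. Let $H(x,s;y,t)$ be the height at $(y,t)$ of the process started at time $s$ from the step $(x-\cdot)^+$. Write $H_t(x,y)=H(x,0;y,t)$ and $G_t=EH_t$. The function $H$ is 1-Lipschitz in $x$ and $y$, nondecreasing in $x$ and nonincreasing in $y$. By monotonicity,
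$$h_t(y)\le h_s(x)+H(x,s;y,t).\tag{2.1}$$

We use four further facts.

* *Finite speed.* Influence travels a distance $n\ge3t$ in time $t$ with probability exponentially small in $n$.
* *Sorting.* Suppose $\inf c>0$. With probability at least $\varepsilon_K>0$, right arrows completely sort a given interval of length at most $K$ in unit time, while no other arrow occurs within distance $K$ of it.
* *Reflection.* The map $\eta(x)\mapsto1-\eta(-x)$ gives the process with reflected rates. It preserves currents and reverses the order of configurations.
* *Symmetry* ([4, Lemma 3.1]; see also [9]). For deterministic rates, possibly depending on time, $X(t)$ has the law of $Y(t)$ for the rates reversed in time on $[0,t]$. If $p=1$, reversing the arrows in time gives equality of the permutations.

### 2.2. Second class particles

For a pair $(\eta,\xi)$, call $x$ a $+$ site if $\eta(x)>\xi(x)$ and a $-$ site if $\eta(x)<\xi(x)$. Discrepancies are never created. Two of opposite sign annihilate at the first arrow on a bond joining them. If a particle is added to $\xi$ at a hole $Z_0$, we write $Z_t$ for the site where the two processes differ.

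Let $\eta\le\zeta\le\xi$. Index the second class particles $\xi-\eta$ in spatial order, with positions $z_k(t)$, and *mark* those that belong to $\zeta$. Arrows between two second class particles do not affect $(\eta,\xi)$, so they may be drawn from an independent family. Given the trajectory of $(\eta,\xi)$, the marks therefore form an exclusion process on the indices, with rates
$$c'_k(t)=c_{z_k(t)}\mathbf 1\{z_{k+1}(t)=z_k(t)+1\}.$$
We call this the *induced process*. The next lemma is a variant of an estimate of Balázs and Seppäläinen [7].

**Lemma 2.1.** *Suppose all $+$ sites of $(\eta,\xi)$ lie to the left of all $-$ sites, and $Z_0$ is the rightmost $+$ site. Add a particle to $\xi$ at $Z_0$. Then the number $N_t$ of $+$ sites strictly right of $Z_t$ satisfies $P(N_t\ge n)\le q^n$. The same bound holds for the number of $-$ sites strictly left of $Z_t$.*

*Proof.* Condition on $(\eta,\xi)$ and on all arrows except those between two $+$ sites. If $Z$ is on a $+$ site, the conditioned arrows move it with that discrepancy until the latter is annihilated, which can happen only when $N=0$. If $Z$ is not on a $+$ site, an arrow between it and a $+$ site puts it on that discrepancy. So the conditioned arrows never increase $N$, and an annihilation replaces $N$ by $(N-1)^+$.

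Number the $+$ sites $0,1,\dots$ from the right. A right arrow between numbers $k+1$ and $k$ sends $N=k+1$ to $k$. A left arrow there can only send $N=k$ to $k+1$. Thus $N$ is dominated by a birth and death chain with time-dependent rates in ratio $q$, subject to additional downward moves. All moves are monotone, and the law $(1-q)q^k$ is reversible for the birth and death moves. This proves the first bound. The second is the reflection of the same argument, applied to $(\eta,\xi+\mathbf 1_{Z})$. ∎

We deduce an approximate converse to (2.1). Formulas of this kind appear in [2].

**Lemma 2.2.** *Given $h$ and $t$, there are random variables $E_y$ with $P(E_y\ge n)\le q^n$ such that for each $x$ some $y$ satisfies*
$$h_t(x)\ge h(y)+H_t(y,x)-E_y.$$
*For a given $x$ we may take $|y-x|\le3t$, except with probability exponentially small in $t$.*

*Proof.* Let $h^y(x)=h(x\wedge y)$; this deletes the particles right of $y$. If $\eta(y)=0$, then $h^y=h^{y-1}$ and we put $E_y=0$. Otherwise $h^y_t=h^{y-1}_t-\mathbf 1\{\cdot\ge Z^y_t\}$, where $Z^y$ is a particle added to $h^{y-1}$ at $y$. Let $E_y$ count the sites right of $Z^y_t$ occupied in the step process from $y$ but not in $h^y_t$. Lemma 2.1 gives its tail.

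Choose $a<x<b$ so far apart that no influence from outside $(a,b]$ reaches bond $x$ by time $t$. Take the largest occupied $y\in(a,b]$ with $Z^y_t\le x$. Then $h_t(x)=h^y_t(x)$. The difference $h(y)+H_t(y,x)-h^y_t(x)$ counts the extra particles of the step process right of $x$, so it is at most $E_y$. If there is no such $y$, then $h_t(x)=h(a)$ and $H_t(a,x)=0$. ∎

**Lemma 2.3.** *Allow deterministic rates $c_x(t)\in[0,1]$.*

*(a) Number the particles in spatial order. The probability that a given particle is at least $n$ sites left of its starting point at time $t$ is at most $Cq^n$.*

*(b) If $\int_0^\infty c_x(t)\,dt=\infty$ for all $x$, then $H_t(0,0)\to\infty$ in probability.*

*Proof.* Both claims are clear if $q=0$. For (a), let the particle start at $0$. By height monotonicity it stays weakly right of the leftmost particle of the stationary process with law $\beta_0$. The measure $\beta_0$ is the product measure with odds $q^{-x}$, conditioned on an event of positive probability. This gives the bound.

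For (b), the function $u_t(x)=Eq^{H_t(0,x)+x/2}\le1$ solves
$$\partial_tu_t(x)=c_x(t)\big[\sqrt{p\bar p}\,(u_t(x-1)+u_t(x+1))-u_t(x)\big].$$
Hence $M=\sup_x\limsup_tu_t(x)$ satisfies $M\le2\sqrt{p\bar p}\,M$, and $M=0$. ∎

## 3. Duality

Let $\eta$ have height $h$ and infinitely many particles left of the origin. Let $\kappa$ be a finite rearrangement of a step, and put
$$S(y)=h(y)+y+\sum_{w>y}\kappa(w).$$
The increments $S(y)-S(y-1)=1-\eta(y)-\kappa(y)$ lie in $\{-1,0,1\}$, and $S(y)\to\infty$ as $y\to-\infty$. If the increment at $y$ is $-1$, call $y$ a *descent*, of *level* $S(y)$.

Take independent $\omega_y$ with $P(\omega_y\ge n)=q^n$, and give a descent the *value* $S(y)-\omega_y$. Let $m$ be the smallest value, and set $\psi(h,\kappa)=Em+\text{const}$. If $\kappa$ is the step at $x$, there is exactly one descent at each level from $h(x)+x$ upwards. We can therefore choose the constant so that $\psi(h,\kappa)=h(x)+x$ in this case.

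The following duality is a form of the $q$-Krawtchouk duality of [12]. Its interpretation as a soft extremum of a path is due to Bufetov and Dordzhiev [11]. We include the short verification.

**Lemma 3.1.** *The generator of any one bond has the same effect on $\psi$ whether it acts on $h$ or on $\kappa$. Hence $E\psi(h_t,\kappa)=E\psi(h,\kappa_t)$, where time-dependent rates are reversed on the right side.*

*Proof.* It suffices to treat
$$\Pi=P(m\ge a)=\prod_{y\text{ descent}}(1-q^{S(y)-a+1}),$$
read as $0$ if some level is below $a$. If $\eta$ or $\kappa$ is constant on the bond $x$, no move changes the levels of the descents.

Otherwise let $s=S(x-1)$. On the bond, $S$ is a valley if both configurations read $10$, a peak if both read $01$, and flat if they differ. In either variable, a valley becomes flat at rate $p$ and a peak becomes flat at rate $\bar p$. From a flat piece, one variable creates a peak at rate $p$, which changes $\Pi$ by $-q^{s-a+1}\Pi$. The other creates a valley at rate $\bar p$, which changes $\Pi$ by $-q^{s-a}\Pi$. These effects agree. If $s<a$, then $\Pi=0$ before and after the move.

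The second claim follows when finitely many rates are nonzero, and in general by finite speed. ∎

**Lemma 3.2.** *Add a particle at a hole $z$ of either $\eta$ or $\kappa$. There is a set $\mathcal D$ of descents left of $z$ such that the increase of $\psi$ is the probability that all descents of smallest value lie in $\mathcal D$. The set $\mathcal D$ contains every descent $y<z$ with $S(y)<\max_{y<w\le z}S(w)$.*

*Proof.* The addition raises $S$ by one to the left of $z$. If the increment at $z$ was $1$, let $\mathcal D$ be all descents left of $z$. If it was $0$, a new descent of level $S(z)$ appears. In that case omit from $\mathcal D$, for each level at least $S(z)$, the last descent left of $z$ at that level.

In both cases the new multiset of levels is obtained from the old one by raising the levels in $\mathcal D$ by one. Since values are integers, the claim follows. ∎

Let $F^y_t(h)=Eh_t(y)$. Let $D_xF^y_t(h)\in[0,1]$ be its increase when a right arrow at bond $x$ is applied to $h$. The next inequality bounds the total influence of the bonds on one side of a second class particle.

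**Lemma 3.3.** *If a particle is added to $\eta$ at $Z_0=z$, then*
$$\sum_{x<z}D_xF^y_t(h)\le\frac{P(Z_t>y)}{1-q}.$$
*Moreover, $\operatorname{Var}H_t(x,y)\le Ct$.*

*Proof.* Fix $\kappa$. Raising $h(x)$ can increase $\psi$ only when $S$ has a valley at $x$, and it then deletes the descent $x$. If $x<z$, this descent belongs to $\mathcal D$.

There is another descent at level $S(x)+1$, so the smallest value among the other descents is $S(x)-k$ for some $k\ge-1$. For such $k$,
$$E(\omega_x-k)^+=\frac{P(\omega_x>k)}{1-q}.$$
So the increase of $\psi$ is $(1-q)^{-1}$ times the probability that $x$ is the unique minimizer. These events are disjoint. By Lemma 3.2, the sum over $x<z$ is at most $(1-q)^{-1}$ times the effect of adding the particle. Now let $\kappa$ be the process at time $t$ started from the step at $y$, and use Lemma 3.1. The added particle increases $h_t(y)$ by $\mathbf 1\{Z_t>y\}$, which proves the inequality.

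The variance is the mean quadratic variation of $s\mapsto F^y_{t-s}(h_s)$. The jumps have size at most one, so it is at most the mean total size of the jumps. Letting $z\to\infty$ shows that right arrows contribute at most $t/(1-q)$. Their contribution minus that of the left arrows is $Eh_t(y)-h_0(y)\ge-t$. ∎

## 4. Stationary measures with one type of particle

Call a configuration *open* if it has infinitely many particles left of the origin and infinitely many holes right of it. The following is a case of [13, Theorem 1 and Proposition 1], up to the normalization of the rates.

**Lemma 4.1.** *An extremal stationary measure is either a blocking measure or a member of $\mathcal E$. If its current $J$ is positive, then it is carried by open configurations and $\inf c\ge J$.*

*Proof.* Suppose $J\le0$. Then $\nu(10)\le q\,\nu(01)$ on every bond, so the density increases across the bond by at least $(1-q)\nu(01)$. Summing shows that configurations are constant far to the left and far to the right.

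If $q=0$ they contain no $10$, and we are done. If $q>0$, the measure is carried by a countable irreducible class. This class has a reversible measure that gains a factor $1/q$ with each right jump. It is summable only for the blocking classes and the two constant configurations.

If $J>0$, then $h_t(0)\to\infty$ by the ergodic theorem, so configurations are open. Finally, $J\le c_x$ by definition. ∎

### 4.1. No stationary second class particle

The use of the divergent integral $\int ds/s$ below is borrowed from Newman and Piza [20]; compare also [18].

**Proposition 4.2.** *There is no stationary law for the pair $(\xi,\xi+\mathbf 1_Z)$ under which $\xi$ is a.s. open.*

*Proof.* Suppose there is. By Lemma 4.1, $\xi$ has current $J>0$. Let $h$ be its height and $h'=h+\mathbf 1\{\cdot<Z\}$. Fix $y>0$.

The functions $f_1=h(0)-h(y)$ and $f_2=h(0)-h'(-y)$ are bounded. Let $P_s$ be the semigroup of the pair. The quadratic variation of the martingale $P_{t-s}f_i$ gives
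$$\int_0^\infty E\sum_xpc_x(D_xP_sf_i)^2\,ds\le\operatorname{Var}f_i<\infty.$$
Both integrands are therefore $o(1/s)$ along some sequence $s\to\infty$. Bonds at distance more than $y+3s$ from the origin have negligible influence. By Cauchy–Schwarz, along this sequence,
$$E\sum_xpc_x|D_xP_sf_i|\to0,\qquad i=1,2.\tag{4.1}$$

By stationarity, $r\mapsto EF^0_s(h_r)$ has derivative $J$. Left arrows decrease $F^0_s$, so $J\le E\sum_xpc_xD_xF^0_s(h)$. Split this sum at $Z$ and apply (4.1) to the two parts:
$$J\le E\sum_{x<Z}D_xF^y_s(h)+E\sum_{x\ge Z}D_xF^{-y}_s(h')+o(1).$$
By Lemma 3.3, its reflection and the stationarity of $Z$,
$$(1-q)J\le P(Z>y)+P(Z\le-y).$$
Letting $y\to\infty$ gives a contradiction. ∎

### 4.2. Ordering

**Proposition 4.3.** *In an ergodic stationary coupling of two extremal measures with positive currents, a.s. $\eta\le\xi$ or $\xi\le\eta$.*

*Proof.* Discrepancies enter an interval at a bounded rate, so the total rate of annihilations on $\mathbb Z$ is finite. Sorting an interval that contains both signs causes an annihilation. Hence, for every $K$,
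$$P(\text{both signs occur in }[x-K,x+K])\to0\qquad\text{as }|x|\to\infty.\tag{4.2}$$

Let $\alpha_x$ be the rate at which a discrepancy crosses bond $x$ with sign opposite to that of the previous one to cross. In a time interval of length $T$ there is at most one such event, unless both signs cross during the interval. By (4.2) and finite speed, $\limsup_{|x|\to\infty}\alpha_x\le1/T$. Thus $\alpha_x\to0$.

Form the word of signs in $(-n,n]$. At each end append the sign that last crossed the corresponding boundary bond. The number of sign changes in this word increases only at the events counted by $\alpha_{\pm n}$, and then by at most one.

Suppose the configuration has infinitely many sign changes. Then, with positive probability, some fixed interval meets four consecutive blocks of equal signs. Sorting the span of the middle two removes two sign changes. So the number decreases at a rate bounded below uniformly in large $n$. This is impossible, since $\alpha_{\pm n}\to0$.

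The total number of sign changes is therefore finite. It cannot increase, so it is constant in time. Suppose it is positive. If some block is finite, sorting a shortest block together with equally many discrepancies of a neighbouring block reduces the number. So there are exactly two blocks, both infinite, say with $+$ on the left.

Add a particle to $\xi$ at the rightmost $+$ site. The positions of the $n$th discrepancies on either side of the sign change are stationary. By Lemma 2.1, $Z_t$ is tight. A Cesàro limit of $(\xi_t,\xi_t+\mathbf 1_{Z_t})$ now contradicts Proposition 4.2. ∎

**Lemma 4.4.** *Let $\nu_1\le\nu_2\le\nu_3$ be in $\mathcal E$. If $\nu_1\ne\nu_2$ and $J(\nu_1)<J(\nu_3)$, then $J(\nu_1)<J(\nu_2)$. If $\nu_2\ne\nu_3$ and $J(\nu_3)<J(\nu_1)$, then $J(\nu_3)<J(\nu_2)$.*

*Proof.* By reflection it suffices to prove the first claim. Take an ergodic stationary coupling. By Proposition 4.3 it satisfies $\eta\le\zeta\le\xi$. The second class particles have positive current, so the index at the origin decreases linearly in time. Apply Lemma 2.3(a) to the induced process. By Borel–Cantelli, each mark is right of the origin at all large integer times.

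If infinitely many marks start left of the origin, the net number crossing it tends to infinity. Sums of a stationary integrable sequence can tend to infinity only if the mean is positive [16]. So $J(\nu_2)>J(\nu_1)$.

Otherwise the number of marks left of any fixed site is finite and stationary, and tends to zero. Then there are no marks, and $\nu_1=\nu_2$. ∎

*Proof of Theorem 1.3.* The events $\{\eta\le\xi\}$ and $\{\xi\le\eta\}$ are absorbing. So in an ergodic coupling, Proposition 4.3 shows that one of them has probability one. This gives the total order, and the ergodic decomposition gives the statement on couplings.

By compactness some $\nu^*\in\mathcal E$ has current $J^*$. By Lemma 4.4, a smaller current occurs at most once on each side of $\nu^*$. ∎

## 5. The multi-type process

### 5.1. Classification

*Proof of Theorem 1.2.* Let $\mathcal C$ be either $\mathcal E$ or the chain $\{\delta_0,\delta_1\}\cup\{\beta_k\}$. In both cases, stationary couplings of two members are ordered. For blocking measures this holds because sorting a large interval orders the two configurations.

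It follows that a countable subfamily of $\mathcal C$ has a unique stationary coupling. Indeed, in a stationary coupling of two such couplings, corresponding coordinates agree. This unique coupling is monotone and extremal.

The function $\theta(\nu)=\sum_x2^{-|x|}\nu(\eta(x)=1)$ is strictly increasing on $\mathcal C$. Choose a countable $\mathcal C_0\subset\mathcal C$ such that every point of $\theta(\mathcal C)$ is a nonincreasing limit of points of $\theta(\mathcal C_0)$. In the stationary coupling $(\eta^\nu)_{\nu\in\mathcal C_0}$, set
$$U_x=\inf\{\theta(\nu):\nu\in\mathcal C_0,\ \eta^\nu(x)=1\}.\tag{5.1}$$
Then $U$ evolves as the multi-type process, and its law is stationary and extremal. For every $\nu\in\mathcal C$, the cut of $U$ at $\theta(\nu)$ has law $\nu$. To see this, add $\eta^\nu$ to the coupling and note that $\theta(\nu_n)\downarrow\theta(\nu)$ forces $\eta^{\nu_n}\downarrow\eta^\nu$.

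For the blocking chain, the law of $U$ is an increasing relabelling of $\beta$. For $\mathcal E$, call it $\mu^c$. All projections of these two laws are extremal.

Conversely, let $Y$ have an extremal stationary law. Its cuts have extremal laws $\nu_a$. An open configuration is not comparable with a blocking one, so by Lemma 4.1 all the $\nu_a$ lie in one of the two chains. Put $F(u)=\inf\{a:\theta(\nu_a)\ge u\}$. The cut of $F(U)$ at $a$ has law $\nu_a$. By uniqueness of the coupling of the rational cuts, $F(U)$ has the law of $Y$. ∎

### 5.2. Generalized speeds for the TASEP

Let $(\eta_t)_{t\in\mathbb R}$ be stationary, with extremal law and positive current. For each hole of $\eta_{-s}$ separately, add a particle there and follow it. We call these particles *tracers*; they coalesce when they meet. Let $T_s$ be the set of their positions at time $0$.

**Lemma 5.1.** *A.s. $T_s$ decreases to the empty set as $s\to\infty$.*

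*Proof.* The limit sets at different times form a stationary system of coalescing tracers. The rate of coalescences in an interval equals the net rate at which tracers enter it, so the total rate on $\mathbb Z$ is finite. Sorting an interval merges its tracers. As in (4.2), the probability of two tracers in $[x-K,x+K]$ therefore tends to zero as $|x|\to\infty$.

Suppose the total rate is positive. Then the net current of tracers is bounded away from zero along a sequence of bonds going to infinity. A single tracer contributes at most one to the net number of crossings. So, for a large fixed time and with probability bounded below, two distinct tracers cross such a bond. By finite speed this contradicts the previous paragraph.

Hence there are no coalescences, and by sorting there is at most one tracer. Proposition 4.2 excludes exactly one. ∎

*Proof of Theorem 1.4.* Reflect the arrows in time. By symmetry, $X(t)$ is the configuration at time $0$ of the process started from the identity at time $-t$. Let $U$ be the state at time $0$ of the stationary process (5.1), driven by the reflected arrows. Two copies that are conditionally independent given the arrows form a stationary coupling, so they coincide. Thus $U$ is a function of the arrows.

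If $U_i<U_j$, then some $\eta=\eta^\nu$ with $\nu\in\mathcal C_0$ has $\eta_0(i)=1$ and $\eta_0(j)=0$. Suppose $X_j(t)<X_i(t)$, and compare the process started at time $-t$ from the step at $X_j(t)$ with $\eta$. Its $+$ sites lie left of its $-$ sites. At time $0$, the site $j$ is a $+$ site and $i$ is a $-$ site. Lemma 2.1 with $q=0$ holds a.s. for all steps at once, and it places a point of $T_t$ in $[j,i]$. By Lemma 5.1 this is impossible for large $t$. ∎

## 6. Random rates: the flux

From now on $c$ is stationary and ergodic. The symbols $\mathbb P$ and $\mathbb E$ include the average over $c$, while $G_t$ is still the mean given $c$.

### 6.1. The limit shape

**Lemma 6.1.** *There is a symmetric law $\lambda$ on $[-1,1]$ with the following properties. Put*
$$g(u)=\int(w-u)^+\lambda(dw),\qquad f(\rho)=\min_u\,[\rho u+g(u)].$$

*(a) A.s. $H_t(0,y)=tg(y/t)+o(t)$ uniformly in $y$. Also $X_0(t)/t\to\lambda$ in law.*

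*(b) If the initial configuration has a.s. a possibly random density $D$, the same on both sides of the origin, then $(h_t(0)-h_0(0))/t\to f(D)$ in $L^1$.*

*(c) There is a stationary multi-type process $W$, translation invariant jointly with $c$, whose cut at $\rho\in[0,1]$ has density $\rho$ a.s. unless $f$ is affine near $\rho$.*

*Proof.* By (2.1) and Kingman's theorem, $H_t(0,\lfloor ut\rfloor)/t$ converges for rational $u$. The limit is invariant under spatial shifts, hence deterministic. The Lipschitz property and finite speed give uniformity. Translation invariance gives $\mathbb EH_t(0,y)=\mathbb E(X_0(t)-y)^+$, which proves (a). It also shows that $Y_0(t)$ has the law of $-X_0(t)$, so $\lambda$ is symmetric by the symmetry of Section 2.1.

Part (b) follows from (a), (2.1) and Lemma 2.2.

For (c), take a Cesàro limit of the process started from i.i.d. uniform labels. Its cut at $\rho$ has mean density $\rho$ and, by (b), mean current $f(\rho)$. Applying (b) to this cut gives $\mathbb Ef(D)=f(\rho)=f(\mathbb ED)$. Concavity of $f$ completes the proof. ∎

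With $\rho(u)=\lambda(-\infty,u]$ we have
$$f(\rho(u))=-\int_{w\le u}w\,\lambda(dw),\qquad\max f=g(0).$$
Also, $f$ has slope $v$ on an interval exactly when $\lambda$ has an atom at $v$. By (2.1), $J^*\le g(0)$ a.s. If $g(0)=0$, then Theorem 1.5 holds with $U\equiv0$. We assume $g(0)>0$. Some cut of $W$ then has positive current, so the rates are bounded below.

### 6.2. Affine pieces

Suppose $f$ has slope $v$ on a maximal interval $[\rho_1,\rho_2]$, with midpoint $\rho$ and length $\Delta>0$. Let $\eta\le\xi$ be a stationary pair with these densities, translation invariant jointly with $c$. The cuts of $W$ are such a pair. Let $h^1,h^2$ be their heights, vanishing at $(0,0)$, and put
$$\bar h=(h^1+h^2)/2,\qquad L=h^1-h^2.$$
Thus $L_t(y)$ is the index of the last second class particle at or left of $y$.

Let $\mathbb P^0$ be the law conditioned on a second class particle at $(0,0)$. By mass transport, the process seen from $(z_k(t),t)$ has the same $\mathbb P^0$-law for all $k$ and $t$.

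The ergodic theorem along rational directions and the Lipschitz property give the following flatness. For each $\varepsilon>0$ and $t$ there is a finite random $A$, with law not depending on $t$, such that for $z=z_0(t)$ and all $y,s$,
$$\big|h^i_s(y)-h^i_t(z)-f(\rho_i)(s-t)+\rho_i(y-z)\big|\le A+\varepsilon(|s-t|+|y-z|).\tag{6.1}$$

Define the *deficit*
$$\delta(x,s;y,t)=H(x,s;y,t)-\bar h_t(y)+\bar h_s(x)\ \ge\ \tfrac12|L_t(y)-L_s(x)|,\tag{6.2}$$
where the inequality is (2.1) for $h^1$ and $h^2$. For real $k$ put
$$\Gamma_k(s,t)=\min_{x,y}\big[\tfrac12|L_s(x)-k|+\delta(x,s;y,t)\big],\qquad\Gamma(t)=\Gamma_0(0,t).$$
Let $H'$ be the step height of the induced process.

**Lemma 6.2.** *Under $\mathbb P^0$ we have $H'_t(0,0)\le2\Gamma(t)$, $\mathbb E^0\Gamma(t)=o(t)$, and $\Gamma(t)\to\infty$ in probability.*

*Proof.* Mark the indices $k\le0$. The resulting process has initial height $\bar h+|L|/2$. Its height at time $t$ is $\bar h_t+L_t/2+H'_t(0,L_t)$. By (2.1), the minimum of $k\mapsto H'_t(0,k)+k/2$ is at most $\Gamma(t)$. This function is $\frac12$-Lipschitz and at least $|k|/2$, which proves the first claim.

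Next, $\Gamma(t)\le\delta(0,0;\lfloor vt\rfloor,t)$. The right side has mean $t[g(v)+\rho v-f(\rho)]+o(t)=o(t)$.

Finally, each gap $z_{k+1}-z_k$ is stationary, and sorting $[z_k,z_{k+1}]$ closes it. So $\int_0^\infty c'_k=\infty$ a.s., and Lemma 2.3(b) applies. ∎

The next bound is in the spirit of Alexander's rate estimates for subadditive functions [3].

**Lemma 6.3.** *If $v>0$, then $\mathbb E^0\Gamma(\ell)\le C\ell^{3/4}$ whenever $\ell=n^4$ for an integer $n\ge1$.*

*Proof.* Use the variance bound of Lemma 3.3 on a net of spacing $t^{2/3}$. It shows that the maximum of $|H_t-G_t|$, as one endpoint ranges over an interval of length $6t$, has mean at most $Ct^{2/3}$. By Lemma 2.2, for integer $t$ and $|z-x|\le6t$, there is a $y$ with $|z-y|\le3t$ and
$$G_{2t}(x,z)\ge G_t(x,y)+G_t(y,z)-Ct^{2/3}.\tag{6.3}$$
We may also assume $|y-x|\le3t$. Indeed, $G_t(x,y)=(x-y)^++O(1)$ when $|y-x|\ge3t$, so moving $y$ to the nearest point of this range costs $O(1)$.

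Let $\bar\delta_t(x,y)\ge0$ be the mean of $\delta(x,0;y,t)$ given $c$. It differs from $G_t(x,y)$ by terms that telescope along paths. So it is subadditive and satisfies (6.3).

Put $r=n^3$ and $T=2^jr$. Repeated use of (6.3) gives a path $(y_i)_{i\le T/r}$ from $0$ to $\lfloor vT\rfloor$, with steps at most $3r$, such that
$$\sum_i\bar\delta_r(y_i,y_{i+1})\le\bar\delta_T(0,\lfloor vT\rfloor)+CTr^{-1/3}.$$
For $0<x\le vT$, follow $n$ steps of the path from the first $y_i\ge x$. This bounds $\min_y\bar\delta_\ell(x,y)$ by $Cr$ plus the sum over those steps. Each step is used by at most $3\ell$ values of $x$, and for at most $3\ell$ values the path ends too early.

Sum over $x$, average over $c$, and let $T\to\infty$. Since $\mathbb E\bar\delta_T(0,\lfloor vT\rfloor)=o(T)$, we get
$$\mathbb E\min_y\bar\delta_\ell(0,y)\le C(r+\ell r^{-1/3})=C'\ell^{3/4}.$$
The left side bounds $\mathbb E\Gamma(\ell)$, and $\mathbb E^0\Gamma(\ell)\le\Delta^{-1}\mathbb E\Gamma(\ell)$. ∎

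### 6.3. No atoms away from zero

We need the following regularity of $g$. It is the analogue of the differentiability of planar limit shapes in percolation [21, 15]. Those results concern i.i.d. weights and are not used here.

**Proposition 6.4.** *The law $\lambda$ has no atom at $v\ne0$.*

The idea is to compare deficits at three equally spaced starting times. Shifting the arrows in time preserves their law given $c$, but it shifts the index when $v\ne0$. As a result, no index can stay much cheaper than index $0$ for long. This forces $\Gamma$ to grow almost linearly.

*Proof.* Suppose there is an atom at $v>0$, and work under $\mathbb P^0$. Put $\Lambda(\ell)=\mathbb E^0\log(1+\Gamma(\ell))$. We show that for a large fixed $K$ and all large $\ell$,
$$\Lambda(3K\ell)\ge\Lambda(\ell)+0.9\log(3K).\tag{6.4}$$
Iterating this contradicts Lemma 6.3.

Take $K=N^{100}$ and $R=N^{99}$. Divide $[0,3K\ell]$ into $K$ *blocks* of length $3\ell$, grouped into $R$ *stretches* of $N$ blocks. For $0\le j<K$ put
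$$s_j=(3j+1)\ell,\qquad\gamma_j=\Gamma_0(s_j,s_j+\ell),\qquad\Sigma=\Gamma(3K\ell).$$
Each $\gamma_j$ has the law of $\Gamma(\ell)$. Below, limits and $o(\cdot)$ terms are in probability, as $\ell\to\infty$ with $K$ fixed.

*Step 1: three starting times.* A *trial* consists of a block $i$, the scale $\tau=\gamma_i/2$, and a number $k\in(\tau/10)\mathbb Z$ with $|k|\le K\tau$. There are at most $21K^2$ trials. Put $d=-k/(\Delta v)$. By Lemma 6.2, $\tau\to\infty$ and $\tau=o(\ell)$. Discard the trial if $2|d|>\ell$; this has vanishing probability.

For $j>i$, let $x=z_0(s_j-2|d|)+\lfloor2v|d|\rfloor$. For $r=0,1,2$ define
$$\Phi_r=\min_{y,y'}\Big[\tfrac\Delta2|y-x|+H(y,s_j+rd;\,y',s_j+rd+\ell)+\rho(y'-y)\Big].$$
Given $c$ and the past at time $s_j-2|d|$, the pairs $(\Phi_0,\Phi_1)$ and $(\Phi_1,\Phi_2)$ have the same law. So the events
$$\mathcal A_j=\{\Phi_0-\Phi_1>\tau/2\},\qquad\mathcal B_j=\{\Phi_1-\Phi_2>\tau/2\}$$
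have equal conditional probabilities. Both are determined by the end of block $j$. Hence the partial products of $1+\mathbf 1_{\mathcal A_j}-\mathbf 1_{\mathcal B_j}$, $j>i$, form a nonnegative martingale of mean one. With probability at least $1-21/K$,
$$\text{no trial has a partial product of size }K^3\text{ or more.}\tag{6.5}$$

Apply (6.1) around $z=z_0(s_j)$ and $z'=z_0(s_j+\ell)$. It gives $x=z+o(\tau)$. It also shows that the expression minimized in $\Phi_r$ equals
$$V_j+\tfrac12|L_{s_j+rd}(y)-rk|+\delta(y,s_j+rd;\,y',s_j+rd+\ell),$$
up to an error $C(A+\varepsilon(|d|+|y-z|+|y'-z'|))$. Here
$$V_j=\bar h_{s_j+\ell}(z')-\bar h_{s_j}(z)+\rho(z'-z)$$
does not depend on $r$. By (6.1) and (6.2), $|y-z|+|y'-z'|$ is at most a constant times the sum of $A$, $|d|$ and the two nonnegative terms after $V_j$. Therefore
$$\Phi_r=V_j+(1+o(1))\,\Gamma_{rk}(s_j+rd,s_j+rd+\ell)+o(\tau).$$
Since $\Gamma_{2k}\ge0$, the following holds with probability tending to one. Whenever
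$$\Gamma_k(s_j+d,s_j+d+\ell)\le\tau/4,\tag{6.6}$$
the event $\mathcal B_j$ fails, and if moreover $\gamma_j\ge\tau$ then $\mathcal A_j$ occurs.

*Step 2: an almost optimal path.* Let $0=t_0\le\dots\le t_n=3K\ell$ be stopping times. Start with the endpoints that attain $\Sigma$, and apply Lemma 2.2 successively at $t_1,\dots,t_{n-1}$. We obtain sites $y_0,\dots,y_n$ with
$$w:=\tfrac12|L_0(y_0)|+\sum_{a=1}^n\delta(y_{a-1},t_{a-1};y_a,t_a)\le\Sigma+\sum_{a=1}^{n-1}E^a(y_{a-1},y_a).$$
Each $E^a(y,y')$ has a geometric tail given the past at $t_a$. By (6.2), $|L_{t_a}(y_a)|\le2w$.

First take $t_1=s_j$, $t_2=s_j+\ell$ and $n=3$. The sums $\sum_yq^{|L_t(y)|/16}$ have a finite mean not depending on $t$. A union bound therefore gives
$$E^a(y,y')\le A'+\big(|L_{t_{a-1}}(y)|+|L_{t_a}(y')|\big)/16,\qquad\mathbb E^0A'\le C.$$
Since $\gamma_j\le w$,
$$\gamma_j\le2\Sigma+A_j,\qquad\mathbb E^0A_j\le C,\tag{6.7}$$
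with $C$ independent of $K$ and $\ell$. In particular, $\max_j\gamma_j\le3\Sigma$ with probability tending to one.

Now take all block endpoints, and the times $s_j+d$ and $s_j+d+\ell$ of all trials. Their number is bounded in terms of $K$, and each is within $CK\Sigma$ of a multiple of $\ell$. A union bound gives
$$E^a(y,y')\le A+\varepsilon|y-z_0(t_{a-1})|+\varepsilon|y'-z_0(t_a)|$$
with $A$ tight. By (6.1), $w\le\Sigma+C_K(A+\varepsilon(w+\Sigma))$. Since $\Sigma\to\infty$, this path has $w\le2\Sigma$ with probability tending to one.

*Step 3: most blocks are cheap.* Call a stretch *good* if the deficits of this path inside it sum to at most $200\Sigma/R$. At least 99% of the stretches are good. Call a block *costly* if $\gamma_j\ge4000\Sigma/R$.

Suppose a good stretch has more than $N/100$ costly blocks. Their values $\gamma_j$ fall into at most $\log_2K$ dyadic classes. For large $N$, one class has more than $3\log_2K+1$ members. Let $i$ be its first member, and put $\tau=\gamma_i/2\ge2000\Sigma/R$. The later members have $\gamma_j\ge\tau$.

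At the start of the stretch, the index $L$ of the path has size at most $4\Sigma$. Choose the $k$ of a trial within $\tau/20$ of it. By (6.2), the index changes by at most $400\Sigma/R$ during the stretch. So for every later block $j$ of the stretch,
$$\Gamma_k(s_j+d,s_j+d+\ell)\le\tau/40+400\Sigma/R\le\tau/4.$$
This is (6.6). The product of this trial then reaches $K^3$, contrary to (6.5).

For large $K$ and then large $\ell$, we conclude that with probability at least $0.99$ we have $\Sigma\ge R$ and at least 98% of the blocks are not costly. For those blocks, $1+\gamma_j\le8000(1+\Sigma)/R$. Use (6.7) for all other blocks and outcomes. Averaging $\log(1+\gamma_j)$ over $j$ gives
$$\Lambda(\ell)\le\Lambda(3K\ell)-0.97\log(R/8000)+C.$$
Since $R=K^{0.99}$, this proves (6.4). ∎

## 7. The speed process for random rates

Let $\lambda_0$ be $\lambda$ with its atom at $0$, if any, removed. By Proposition 6.4 it has no atoms. Let $[-b,b]$, $b\ge0$, be the largest symmetric interval of $\lambda_0$-measure zero.

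### 7.1. Existence of speeds

*Proof of Theorem 1.5(i).* Take $\rho\in(0,1)$ such that $f$ is not affine near $\rho$ and $\lambda$ has a unique $\rho$-quantile $u$. Let $\nu$ be the law, given $c$, of the cut of $W$ at $\rho$. Let $\kappa^x_t$ be the cut of $Y(t)$ at $x$.

By Lemma 3.1 and stationarity, $\int\psi(h,\kappa^x_t)\,d\nu-J(\nu)t$ is a martingale, where $h(0)=0$. Hence
$$M_t=\int\big[\psi(h,\kappa^0_t)-\psi(h,\kappa^{-1}_t)\big]\,d\nu$$
is a martingale. The two cuts differ by a particle at $X_0(t)$, so $0\le M_t\le1$ by Lemma 3.2. Thus $M_t$ converges a.s.

For $\nu$-a.e. $h$, Lemma 6.1(a) gives
$$S(y)=t\big[(1-\rho)y/t+g(y/t)\big]+o(t+|y|).$$
The function in brackets has its unique minimum at $y/t=u$. Also $\omega_y=o(|y|)$, and the leftmost minimizer of $S$ is a descent. So the descents of smallest value lie within $o(t)$ of $ut$.

By Lemma 3.2, $M_t\to1$ along any sequence of times with $X_0(t)/t\ge u+\varepsilon$, and $M_t\to0$ along any sequence with $X_0(t)/t\le u-\varepsilon$. Hence $u$ is a.s. not interior to the interval $I$ of limit points of $X_0(t)/t$.

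Using a countable dense set of such $\rho$, we find that $\lambda_0(I)=0$ a.s. If $I$ is not a point, it lies in one of the countably many maximal closed $\lambda_0$-null intervals $I'$. Convergence in law gives $\mathbb P(I\subset I')\le\lambda(I')$, which vanishes unless $I'=[-b,b]$.

So a.s. either $I\subset[-b,b]$, or $X_0(t)/t$ converges to a limit outside $[-b,b]$. Let $U_0$ be $0$ in the first case and the limit in the second. Since $\lambda([-b,b]\setminus\{0\})=0$, we have $X_0(t)/t\to U_0$ in probability. ∎

### 7.2. Stationarity and classification

*Proof of Theorem 1.5(ii).* Choose $t_k\to\infty$ along which all the speeds converge a.s. We use the symmetry argument of [4]. For a.e. $c$ and each $s$, both $Y(t_k)/t_k$ and $Y(t_k+s)/t_k$ converge in law to $U$. The evolution is continuous in the labels, so the law of $U$ given $c$ is stationary.

Let $\nu_u$ be the law of the cut at $u$, given $c$, and $\nu_{0-}$ that of $\mathbf 1\{U<0\}$. The process $U$ is a factor of the rates and the arrows, so it is translation ergodic under $\mathbb P$. Thus, for rational $u$ and a.e. $c$, almost all ergodic components of $\nu_u$ have density $\rho(u)$. By Lemma 6.1(b) they have current $f(\rho(u))$. Taking $u=0$ shows $J^*=g(0)$. Taking monotone limits shows $J(\nu_u)=f(\rho(u))$ for all $u$.

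Let $u$ be rational with $|u|>b$. The components of $\nu_u$ and $\nu_{-u}$ lie in $\mathcal E$. They have the same current, which is below $J^*$, and different densities. By Theorem 1.3, both measures are extremal. These cuts determine $U$, and their stationary coupling is unique. So the law of $U$ is extremal, and all its cuts lie in $\mathcal E$.

By Proposition 6.4, $J(\nu_u)$ takes every value in $[0,J^*)$ for some $u<0$ and for some $u>0$. By Theorem 1.3, these are all the members of $\mathcal E$ with current below $J^*$.

Let $\nu\in\mathcal E$ have current $J^*$. Suppose $\nu\le\nu_u$ for some $u<-b$. Choose $u'\in(u,-b)$ with $J(\nu_u)<J(\nu_{u'})<J^*$. The triple $\nu\le\nu_u\le\nu_{u'}$ contradicts Lemma 4.4. Hence $\nu\ge\nu_{0-}$, and similarly $\nu\le\nu_0$. By Lemma 7.1 below, $\nu$ is one of these two measures.

So every member of $\mathcal E$ is obtained by cutting $U$. The process (5.1) is therefore a nondecreasing function of $U$, and the theorem follows. ∎

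### 7.3. Particles of speed zero

**Lemma 7.1.** *For a.e. $c$, no member of $\mathcal E$ lies strictly between $\nu_{0-}$ and $\nu_0$.*

*Proof.* We may assume $\lambda(\{0\})>0$. Apply Section 6.2, with $v=0$, to the stationary pair $\eta\le\xi$ with these laws. Let $\mathcal T$ be its trajectory over all real times, together with $c$.

Run the induced multi-type process with the rates $c'$ read backwards from time $t$ to time $s$. Let $a_k(s,t)$ be the probability, given $\mathcal T$, that no arrow ever joins the particles started at $k$ and $k+1$. We first show that a.s.
$$a_k(-\infty,t)=0\quad\text{for a.e. }t\text{ with }c'_k(t)>0.\tag{7.1}$$

The argument adapts the count of swaps in [4, Section 9]. Start the induced multi-type process from the identity at time $0$. Let $R(t)$ be the $\mathbb P^0$-mean number of positive labels left of label $0$. If label $k>0$ is left of label $0$, one of them has moved at least $k/2$. The mean absolute displacement of a label is $2\mathbb E^0H'_t(0,0)$. So $R(t)=o(t)$ by Lemma 6.2.

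By symmetry, the labels at indices $0$ and $1$ are in increasing order at time $t$ with conditional probability $\bar p+pa_0(0,t)$. Each swap changes the number of inversions by one. Mass transport and stationarity give
$$R'(t)=p\,\mathbb E^0[c'_0(t)a_0(0,t)]=p\,\mathbb E^0[c'_0(0)a_0(-t,0)].$$
This is nonincreasing in $t$, so it tends to zero. That proves (7.1).

Fix $c$ for which (7.1) holds a.s. Suppose that $\eta\le\zeta\le\xi$ is stationary and ergodic, with three distinct marginals. Consider the marks defined by $\zeta$, given $\mathcal T$.

Let $\kappa$ be the step at $k$, and let $\kappa'$ be obtained by moving its rightmost particle one site to the right. Lemma 3.1 gives
$$\psi(h,\kappa')-\psi(h,\kappa)=\mathbf 1\{10\}-q\mathbf 1\{01\},$$
where the patterns are read on bond $k$. The processes started from $\kappa$ and $\kappa'$ differ by the position of one particle. They merge at the first arrow joining their two discrepancies. By Lemmas 3.1 and 3.2, the marks on bond $k$ at time $t$ satisfy
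$$\big|P(10\mid\mathcal T)-qP(01\mid\mathcal T)\big|\le a_k(s,t).$$
This holds whatever the marks are at time $s$, since by finite speed we may insert marks far to the left.

By (7.1), all the conditional currents of marks vanish. So the conditional probability $r_k$ that index $k$ is marked does not depend on time. At a.e. time with $c'_k>0$,
$$r_{k+1}-r_k=(1-q)P(01\mid\mathcal T)\ge0.$$
Every bond is active for a set of times of positive measure. If $r$ were constant, no marks would ever move and all indices would have the same mark. Then $\zeta$ would equal $\eta$ or $\xi$. So $r$ is nondecreasing, bounded and not constant.

Consider the second class particle whose index is the first maximizer of $r_{k+1}-r_k$. This choice commutes with time shifts, so the position of that particle is a stationary process. It follows that $z_k(t)$ is tight for each $k$.

Finally, mark instead the indices $k\ge1$ at time $0$, and call the resulting process $\zeta'$. Add a particle to it at $Z_0=z_0(0)$. By Lemma 2.1 and its reflection, the number of unmarked second class particles right of $Z_t$ and the number of marked ones left of $Z_t$ are tight. By conservation of marks, the index of $Z_t$ is the second number minus the first. Hence $Z_t$ is tight.

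Since $\eta\le\zeta'\le\xi$, a Cesàro limit of $(\zeta'_t,\zeta'_t+\mathbf 1_{Z_t})$ is carried by open configurations. This contradicts Proposition 4.2. ∎
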